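\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary}
\numberwithin{equation}{section}
\newcommand{\PV}{\mathbb{P}V}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[$C^1$-continuity of center Lyapunov exponents]{$C^1$-continuity of center Lyapunov exponents for diffeomorphisms with bounded $C^{1+\alpha}$ norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the center Lyapunov exponents of accessible, bunched, volume-preserving partially hyperbolic diffeomorphisms with two-dimensional center are continuous at every point, for the $C^1$ topology on $C^{1+\alpha}$-bounded sets. In particular, non-uniform hyperbolicity is open in these sets. No symplectic structure, pinching condition or periodic point is required. The proof applies to all two-dimensional cocycles with holonomies over such maps, and it settles a conjecture of Backes, Poletti and S\'anchez.
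\end{abstract}

\maketitle

\section{Introduction}

Pesin's theory \cite{P} gives a detailed description of conservative diffeomorphisms none of whose Lyapunov exponents vanish. Whether this property, \emph{non-uniform hyperbolicity}, survives a perturbation is a question about the continuity of the exponents. The answer depends on the regularity of the perturbation.

In the $C^1$ topology the exponents are often discontinuous, as Bochi showed for surfaces \cite{B1} and for partially hyperbolic symplectic maps \cite{B2}. On the other hand, continuity holds for random matrix products \cite{BV,AEV} and for two-dimensional fiber-bunched cocycles over hyperbolic systems \cite{BBB}. These results rely on a product structure of the invariant measure, which is not available for accessible partially hyperbolic systems.

For such systems, Liang, Marin and Yang \cite{LMY1,LMY2}, building on \cite{ASV,M}, studied a class $\mathcal E^N$ of pinched and bunched diffeomorphisms with two-dimensional center and $C^2$ distance less than $N$ to the identity. In the symplectic case they proved that non-uniform hyperbolicity is $C^1$-open in $\mathcal E^N$, and that the center exponents are continuous on an open and dense subset. In the volume-preserving case they need a periodic point with suitable center eigenvalues, and the condition they show to be open is that the two center exponents differ. We prove continuity everywhere, under weaker hypotheses. Definitions and precise statements are in Section 2.

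\begin{thmA}
Among accessible, $\alpha$-bunched, volume-preserving diffeomorphisms with two-dimensional center and $C^{1+\alpha}$ norm at most $N$, the center Lyapunov exponents are $C^1$-continuous at every point.
\end{thmA}

Backes, Poletti and S\'anchez \cite{BPS} proved that positivity of the exponent is an open condition for fiber-bunched $SL(2,\mathbb R)$ cocycles over an accessible, center bunched, volume-preserving diffeomorphism. They conjectured that the exponent is continuous \cite[Conjecture 2.1]{BPS}. The next result proves this conjecture, and also allows the base map to vary.

\begin{thmB}
The Lyapunov exponents of two-dimensional cocycles with holonomies are continuous at every cocycle over an accessible, bunched, volume-preserving diffeomorphism.
\end{thmB}

Accessibility cannot be omitted here \cite[Theorem B]{BPS}. It enters through a version for singular measures of the julienne argument of Burns and Wilkinson \cite{BW}, which also yields the following.

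\begin{thmC}
For such a diffeomorphism, the volume is the only invariant probability that is both a Gibbs $u$-state and a Gibbs $s$-state.
\end{thmC}

Theorem A extends to center bundles of any dimension that have a dominated splitting into lines and planes. We do not know whether it holds for arbitrary center bundles of dimension three or more: the construction in Section 6 is two-dimensional.

\section{Preliminaries and Statements}

Let $M$ be a closed connected manifold. A diffeomorphism $g$ is \emph{partially hyperbolic} if there are a non-trivial invariant splitting $TM=E^s\oplus E^c\oplus E^u$, a Riemannian metric, and positive continuous functions $\upsilon,\hat\upsilon<1$ and $\gamma,\hat\gamma$ such that at every point
\begin{equation}\label{ph}
\begin{gathered}
\|Dg|E^s\|<\upsilon<\gamma<\|(Dg|E^c)^{-1}\|^{-1},\\
\|Dg|E^c\|<\hat\gamma^{-1}<\hat\upsilon^{-1}<\|(Dg|E^u)^{-1}\|^{-1}.
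\end{gathered}
\end{equation}
It is \emph{$\alpha$-bunched} if moreover $\upsilon^\alpha<\gamma\hat\gamma$ and $\hat\upsilon^\alpha<\gamma\hat\gamma$. For $*=s,u$, the bundle $E^*$ is tangent to a foliation $W^*$. We write $d^*$ for the distance along its leaves and $W^*_r(x)$ for the closed leaf ball of radius $r$. The map is \emph{accessible} if any two points can be joined by finitely many arcs contained in leaves of $W^s$ or $W^u$. It is \emph{volume-preserving} if it preserves a probability equivalent to the Riemannian volume.

\medskip
\noindent\textbf{Standing assumption.} \emph{We fix $0<\alpha\le1$ and a $C^{1+\alpha}$ partially hyperbolic diffeomorphism $f$ which is $\alpha$-bunched, accessible and volume-preserving, with invariant volume $\mu$.}
\medskip

For $\alpha=1$ we mean that $Df$ is Lipschitz. We say that $f_k\to f$ \emph{boundedly} if $f_k\to f$ in the $C^1$ topology and the $C^{1+\alpha}$ norms of the $f_k$ are bounded. We always discard finitely many terms, so that \eqref{ph} holds for all $f_k$ with the same functions. We fix $\theta<1$ with $\upsilon,\hat\upsilon<\theta$. Constants denoted by $C$ do not depend on $k$.

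Local strong manifolds depend continuously, in the $C^1$ topology, on the point and on the map. After multiplying the metric by a large constant, we may assume that balls of radius $4$ lie in exponential charts and in foliation boxes, that the disks $W^*_4(x)$ are almost flat, and that $d^*(x,y)\le 2d(x,y)$ for $y\in W^*_2(x)$.

An invariant probability is a \emph{Gibbs $u$-state} if its conditional measures along $W^u$ are absolutely continuous. Gibbs $s$-states are defined using $W^s$, and an \emph{$su$-Gibbs state} is a measure with both properties. We use three standard facts \cite{PS}, \cite[Chapter 11]{BDV}. An invariant volume is an $su$-Gibbs state. Almost every ergodic component of an $su$-Gibbs state is an $su$-Gibbs state. Finally, the conditional densities $\varrho$ of a Gibbs $u$-state of $g$ satisfy
\begin{equation}\label{density}
\frac{\varrho(y)}{\varrho(x)}=\prod_{j\ge1}\frac{J^u(g^{-j}x)}{J^u(g^{-j}y)},\qquad J^u=|\det Dg|E^u|.
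\end{equation}
By bounded distortion, this ratio is at most a constant $D$ when $y\in W^u_2(x)$, uniformly along a boundedly convergent sequence.

Let $V$ be a continuous Riemannian vector bundle of rank two over $M$, and $\pi\colon\PV\to M$ its projectivization. A \emph{cocycle} over $g$ is a continuous automorphism $F$ of $V$ covering $g$. Its Lyapunov exponents for an ergodic measure $\nu$ are denoted by $\lambda_+(F,\nu)\ge\lambda_-(F,\nu)$. A linear map and its projectivization are denoted by the same letter.

\begin{defn}
\emph{Holonomies} for $F$ are linear isomorphisms $H^*_{x,y}\colon V_x\to V_y$, defined for $*=s,u$ and $y\in W^*(x)$, which are continuous on the set of pairs with $y\in W^*_2(x)$ and satisfy
\[
H^*_{y,z}H^*_{x,y}=H^*_{x,z},\qquad F_yH^*_{x,y}=H^*_{gx,gy}F_x .
\]
Let $F_k$ and $F$ be cocycles with holonomies over $f_k$ and $f$. We write $F_k\to F$ if the cocycles converge uniformly on unit vectors, and $H^{*,k}_{x_k,y_k}\to H^*_{x,y}$ whenever $x_k\to x$, $y_k\to y$ and $y_k\in W^{*,k}_2(x_k)$.
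\end{defn}

We can now state the results precisely. Let $\lambda^c_i(g,x)$ be the center Lyapunov exponents, in decreasing order and with multiplicity. For $f$ they are constant almost everywhere, by Corollary \ref{conseq}(b).

\begin{thmA}
Suppose that $\dim E^c\le2$ or, more generally, that $E^c$ has a dominated splitting into bundles of dimension at most two. Given $N,\epsilon>0$, there is a $C^1$ neighborhood $\mathcal U$ of $f$ such that every volume-preserving $g\in\mathcal U$ with $C^{1+\alpha}$ norm at most $N$ satisfies
\[
|\lambda^c_i(g,x)-\lambda^c_i(f)|<\epsilon\quad\text{for every $i$ and almost every $x$.}
\]
\end{thmA}

\begin{corA}
In the set of all $f$ as in Theorem A with $C^{1+\alpha}$ norm at most $N$, non-uniform hyperbolicity is $C^1$-open and the entropy of the volume is $C^1$-continuous.
\end{corA}

The pinching condition of \cite{LMY2} forces $\alpha<1$, so these statements apply to every element of the symplectic and volume-preserving classes $\mathcal E^N$.

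\begin{thmB}
Let $f_k\to f$ boundedly, and let $\nu_k$ be an ergodic $su$-Gibbs state of $f_k$. If $F_k\to F$ are cocycles with holonomies on $V$, over $f_k$ and $f$, then
\[
\lambda_\pm(F_k,\nu_k)\to\lambda_\pm(F,\mu).
\]
\end{thmB}

Fiber-bunched H\"older cocycles have holonomies that vary continuously with the cocycle \cite[Section 3]{ASV}. Thus the conjecture in \cite{BPS} follows by taking $\alpha=1$, $f_k=f$ and $\nu_k=\mu$.

\begin{thmC}
The measure $\mu$ is the only $su$-Gibbs state of $f$.
\end{thmC}

\subsection*{Strategy of the proofs}
Suppose that the top exponents of $F_k$ stay below that of $F$. Then orbits of $F_k$ spend long stretches near the slow Oseledets direction $b$ of $F$. In Section 6 we use these stretches to build functions on $V$ that have very large integral but are invariant up to a bounded error.

After normalization the cocycles preserve area. In Section 5, an entropy computation shows that the resulting measures on $\PV$ behave like $su$-Gibbs states, again up to a bounded error. This is a quantitative form of the idea behind the Invariance Principle \cite{L,AV,TY}.

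In Section 7 we zoom in near $b$. The errors disappear, and we obtain a non-zero invariant Radon measure with no net flux away from $b$. By Section 4 this measure is absolutely continuous over $M$. Birkhoff's theorem then shows that it does flow away from $b$, a contradiction.

\section{Continuity of holonomies}

For $E=E^c$, the next statement is due to Saghin \cite{S}, after \cite{ASV,M,LMY2}. We include a proof because we also need it for subbundles.

\begin{prop}\label{hol}
Let $f_k\to f$ boundedly. Let $TM=E^-\oplus E\oplus E^+$ be a dominated splitting for $f$ with $E\subset E^c$ of rank two, and let $E_k$ be the continuation of $E$. Then $Df|E$ and $Df_k|E_k$ have holonomies. Identifying $E_k$ with $E$ by projection, we have $Df_k|E_k\to Df|E$.
\end{prop}

\begin{proof}
We treat the stable holonomy. Let $g$ be $f$ or $f_k$, let $\Pi^-,\Pi,\Pi^+$ be the projections of its splitting, and let $I_{x,y}$ denote parallel transport. For $y\in W^s_2(x)$ put $x_j=g^jx$, $y_j=g^jy$ and
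\[
\Delta_j=(Dg_{y_j})^{-1}I_{x_{j+1},y_{j+1}}Dg_{x_j}-I_{x_j,y_j}.
\]
Then $\|\Delta_j\|\le Cd(x_j,y_j)^\alpha$, and
\begin{equation}\label{tele}
(Dg^n_y)^{-1}I_{x_n,y_n}Dg^n_x=I_{x,y}+\sum_{j<n}(Dg^j_y)^{-1}\Delta_jDg^j_x .
\end{equation}
After boundedly many steps the two orbits are so close that \eqref{ph}, with the functions evaluated at $x_j$, holds along both.

Compose \eqref{tele} with $\Pi$ and restrict it to $E_x$. The $j$-th term has norm at most $C\prod_{i<j}(\upsilon^\alpha/\gamma\hat\gamma)(x_i)$. Hence, with $P_{x,y}=\Pi I_{x,y}|E_x$, the limit
\[
H^s_{x,y}=\lim_n\,(Dg^n_y)^{-1}P_{x_n,y_n}Dg^n_x
\]
exists uniformly in $(g,x,y)$. It is continuous in these three variables and equivariant, and $H^s_{x,x}=\mathrm{id}$.

Now compose \eqref{tele} with $\Pi^+$ and restrict it to $E^-_x\oplus E_x$. By domination the left side tends to zero, so $\|\Pi^+I_{x,y}|E^-_x\oplus E_x\|\le Cd^s(x,y)^\alpha$. In the same way $\|(\Pi+\Pi^+)I_{x,y}|E^-_x\|\le Cd^s(x,y)^\alpha$. These two bounds give
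\[
\|P_{y,z}P_{x,y}-P_{x,z}\|\le C\big(d^s(x,y)+d^s(y,z)\big)^\alpha .
\]
Applying this at $x_n,y_n,z_n$ and using bunching, we get $H^s_{y,z}H^s_{x,y}=H^s_{x,z}$. Equivariance extends $H^s$ to whole leaves.
\end{proof}

\section{Balanced measures}

We need a weak form of the Gibbs property that makes sense for infinite measures and passes to limits. Given a cocycle with holonomies, a function $\psi\ge0$ on $\PV$ and $p\in\PV_x$, put
\[
U^*_r\psi(p)=\int_{W^*_r(x)}\psi(H^*_{x,y}p)\,dy ,
\]
where $dy$ is the leaf volume. A subset of $\PV$ is \emph{saturated} if it is invariant under both holonomies.

\begin{defn}
A Radon measure $\rho$ on an open saturated set $\Omega\subset\PV$ is \emph{balanced} if there are $C_0>0$ and $r_0\in(0,1]$ such that, for $*=s,u$ and all Borel functions $\varphi,\psi\ge0$ on $\Omega$,
\begin{equation}\label{bal}
\int\varphi\,U^*_{r_0}\psi\,d\rho\le C_0\int\psi\,U^*_1\varphi\,d\rho .
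\end{equation}
Balanced measures on $M$ are defined in the same way, with the fibers reduced to points.
\end{defn}

Both sides are Radon measures in each variable, so it suffices to check \eqref{bal} for continuous functions with compact support. Taking indicator functions gives
\begin{equation}\label{mt}
U^*_{r_0}1_{X'}\ge\ell\ \text{ on }X,\quad U^*_11_X\le\ell'\ \text{ on }X'\quad\Longrightarrow\quad \ell\rho(X)\le C_0\ell'\rho(X').
\end{equation}

\subsection{A family of subordinate partitions}
We use the partitions of Ledrappier and Strelcyn \cite{LS}, but we average over their parameter instead of choosing it. Let $f_k\to f$ boundedly, let $g$ be $f$ or $f_k$, and let $\nu$ be a Gibbs $u$-state of $g$.

\begin{lemma}\label{part}
There are $r_0>0$, independent of $g$ and $\nu$, and measurable partitions $\xi^\sigma$, $\sigma\in[1/8,1/4]$, such that:
\begin{enumerate}
\item[(a)] $\xi^\sigma(x)\subset W^u_1(x)$, and $g^{-1}\xi^\sigma$ refines $\xi^\sigma$;
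\item[(b)] for every $x$, the inclusion $W^u_{r_0}(x)\subset\xi^\sigma(x)$ holds for at least half of the parameters $\sigma$;
\item[(c)] for almost every $\sigma$, the conditional measures of $\nu$ on the atoms of $\xi^\sigma$ have densities that vary by a factor of at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M$ by balls $B(o_i,1/8)$, $1\le i\le q$. Let $\mathcal P^\sigma$ be the partition generated by the balls $B(o_i,\sigma)$, and put
\[
\xi^\sigma(x)=\{y\in W^u_1(x): g^{-j}y\in\mathcal P^\sigma(g^{-j}x)\text{ for all }j\ge0\}.
\]
The atoms of $\mathcal P^\sigma$ have diameter at most $1/2$. So this defines a measurable partition, and (a) holds.

If $r\le1$ and $W^u_r(x)\not\subset\xi^\sigma(x)$, then $|d(g^{-j}x,o_i)-\sigma|\le\theta^jr$ for some $i,j$. The proportion of such $\sigma$ is at most $16qr/(1-\theta)$. This proves (b). By Fubini's theorem it also shows that, for almost every $\sigma$, the atom of $\nu$-almost every point is a neighborhood of that point in its leaf. Then (c) follows from \eqref{density}.
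\end{proof}

Fix $\sigma$ as in (c). Let $\psi\ge0$ be a function on $M$, $\PV$ or $V$, and let $p$ lie over $x$. We write $\widetilde U\psi(p)$ for the integral of $\psi(H^u_{x,y}p)\,dy$ over $\xi^\sigma(x)$. We write $\E_n\psi(p)$ for the mean of $\psi(H^u_{x,y}p)$ over $y\in(g^{-n}\xi^\sigma)(x)$, with respect to the conditional measure of $\nu$. The lemma gives
\begin{equation}\label{swap}
U^u_{r_0}\psi\le2\operatorname*{mean}_\sigma\widetilde U\psi,\qquad \widetilde U\psi\le U^u_1\psi,\qquad (\E_0\varphi)\,\widetilde U\psi\le D\,(\E_0\psi)\,\widetilde U\varphi .
\end{equation}
Integrating, and doing the same for $g^{-1}$, we see that $su$-Gibbs states are balanced, with constants $r_0$ and $2D$.

\subsection{Densities are preserved by holonomies}
Let $\rho$ be a balanced measure on $\Omega$, for a cocycle over $f$. For $x\in M$ and an open set $O\subset\Omega$, put
\[
\Theta(x,O)=\limsup_{r\to0}\frac{\rho(O\cap\pi^{-1}B(x,r))}{\vol B(x,r)} .
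\]
A point $p\in\Omega$ is \emph{finite} if $\Theta(\pi p,O)<\infty$ for some neighborhood $O$ of $p$. It is \emph{null} if $\Theta(\pi p,O)=0$ for some neighborhood $O$ of $p$.

\begin{prop}\label{harnack}
The set of finite points and the set of null points are saturated. The same holds for balanced measures on $M$.
\end{prop}

The proof adapts the juliennes of \cite{BW} to measures. A second difference estimate takes the place of fake foliations.

\begin{proof}
By symmetry it suffices to treat stable holonomies along short arcs. Let $x'\in W^s_\epsilon(x)$, where $\epsilon$ is a small constant, and let $p'=H^s_{x,x'}p$. Given a neighborhood $O'$ of $p'$, we will find a neighborhood $O$ of $p$ with $\Theta(x,O)\le C\,\Theta(x',O')$.

By bunching, we can choose continuous functions $\tau$ and $\beta$ with
\[
\upsilon<\tau<\gamma,\qquad \hat\gamma^{-1}<\beta<\hat\upsilon^{-1},\qquad \upsilon^\alpha\beta<\tau .
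\]
Write $x_j=f^jx$ and $\beta_j=\prod_{i<j}\beta(x_i)$, and define $\tau_j$ and $\upsilon_j$ similarly. For small $r$, let $n$ be the least integer with $\upsilon_n\le r\tau_n$. For $j\le n$ we have $r\beta_j\le C\upsilon_j\beta_j/\tau_j$, which decays exponentially in $j$. Consequently
\begin{equation}\label{small}
\sum_{j\le n}(r\beta_j)^\kappa\to0\quad\text{as }r\to0,\qquad\text{for every }\kappa>0 .
\end{equation}
For $z\in\{x,x'\}$ define
\[
J(z,K)=\{y: d(f^jy,f^jz)\le Kr\beta_j\text{ for }0\le j\le n\},\qquad v_r=\frac{(r\beta_n)^{\dim E^u}}{\prod_{j<n}J^u(x_j)} .
\]
The function $\log J^u$ is H\"older continuous. By \eqref{small}, the unstable Jacobian of $f^n$ on $J(z,K)$ is therefore comparable to $\prod_{j<n}J^u(x_j)$.

We work in the charts $\exp_{x_j}$, with the norm given by the maximum of the norms of the three components. Points at time $j$ will be $C\epsilon$-close to $x_j$, so \eqref{ph} holds at them with the functions evaluated at $x_j$. Terms $o(\cdot)$ refer to $r\to0$ and are uniform in $j\le n$.

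\begin{claim}
There is $K_1$ such that, for $y\in B(x,r)$, the set $W^u_{K_1r}(y)\cap J(x,K_1)$ has leaf volume at least $v_r/C$.
\end{claim}

Let $\Sigma_j$ be the local disk $\exp_{x_j}(E^s\oplus E^c)$. Let $y_0$ be the point of $W^u_1(y)\cap\Sigma_0$, so that $\|y_0\|\le C_1r$. Let $y_{j+1}$ be the point of $W^u_1(fy_j)\cap\Sigma_{j+1}$. If $\|y_j\|\le C_1r\beta_j$, then $fy_j=Df_{x_j}y_j+o(r\beta_j)$. Hence
\[
d^u(fy_j,y_{j+1})=o(r\beta_j),\qquad \|y_{j+1}\|\le\hat\gamma(x_j)^{-1}\|y_j\|+o(r\beta_j)\le C_1r\beta_{j+1}.
\]
By induction these bounds hold up to time $n$. Since $\beta\hat\upsilon<1$, they give
\[
f^{-1}W^u_{r\beta_{j+1}}(y_{j+1})\subset W^u_{r\beta_j}(y_j).
\]
Thus $f^{-n}W^u_{r\beta_n}(y_n)$ is contained in the set of the claim, for a suitable $K_1$. Its volume is at least $v_r/C$.

\begin{claim}
There is $K_2$ such that, for $y\in J(x,K_1)$, some $y'\in W^s_{C\epsilon}(y)$ satisfies $W^s_r(y')\subset J(x',K_2)$.
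\end{claim}

Denote the coordinates of $f^jx'$, $f^jy$ and $f^jy'$ by $P_j$, $Q_j$ and $P_j+Q_j+\zeta_j$. The local stable manifold of $y$ is a graph over $E^s_x$, so we can choose $y'\in W^s_{C\epsilon}(y)$ with $\zeta^s_0=0$. For $j\le n$ we have $\|P_j\|,\|\zeta_j\|\le C\epsilon\upsilon_j$ and $\|Q_j\|\le Cr\beta_j$.

In the charts $f(0)=0$, and $\|f(P+Q)-f(P)-f(Q)\|\le C\|P\|^\alpha\|Q\|$. Therefore
\begin{align*}
\|\zeta_{j+1}-Df_{x_j}\zeta_j\|&\le C\|P_j\|^\alpha\|Q_j\|+C(\|P_j\|+\|Q_j\|+\|\zeta_j\|)^\alpha\|\zeta_j\|\\
&\le Cr\tau_j+C\epsilon^\alpha\|\zeta_j\| .
\end{align*}
Let $Z=\max_{j\le n}\|\zeta_j\|/(r\tau_j)$. We estimate the stable component forward from $\zeta^s_0=0$, using $\upsilon/\tau<1$. We estimate the other two components backward from $\|\zeta_n\|\le C\upsilon_n\le Cr\tau_n$, using $\tau/\gamma<1$. Summing the geometric series gives $Z\le C+C\epsilon^\alpha Z$, with $C$ independent of $\epsilon$. Thus $Z\le 2C$ if $\epsilon$ is small. It follows that
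\[
d(f^jy',f^jx')\le C\|Q_j+\zeta_j\|\le Cr\beta_j .
\]
The claim follows, because $f^jW^s_r(y')$ has radius at most $r\upsilon_j\le r\beta_j$.

\begin{claim}
For every $y$, the set $W^u_1(y)\cap J(x',K_2)$ has leaf volume at most $Cv_r$.
\end{claim}

We have $d^u\le2d$ at leaf distances up to $2$. By \eqref{small} and induction on $j\le n$, the $j$-th image of this set has leaf diameter at most $4K_2r\beta_j$. Taking $j=n$ proves the claim.

\medskip
We take $\epsilon$ so small that $C\epsilon<r_0/2$. Choose neighborhoods $O\Subset O_1$ of $p$ and $O_2\Subset O'$ of $p'$ with the following property: for small $r$, the stable holonomy from $y$ to any point of $W^s_r(y')$ in Claim 2 sends $O_1\cap\PV_y$ into $O_2$. This is possible by continuity of the holonomy. Put
\begin{align*}
X_0&=O\cap\pi^{-1}B(x,r),& X_1&=O_1\cap\pi^{-1}J(x,K_1),\\
X_2&=O_2\cap\pi^{-1}J(x',K_2),& X_3&=O'\cap\pi^{-1}B(x',(K_2+2)r).
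\end{align*}
A local leaf of $W^*$ meets a ball of radius $Cr$ in a set of volume $O(r^{\dim E^*})$. Applying \eqref{mt} along $W^u$, $W^s$ and $W^u$, with Claims 1, 2 and 3 respectively, we get
\[
v_r\,\rho(X_0)\le Cr^{\dim E^u}\rho(X_1),\qquad \rho(X_1)\le C\rho(X_2),\qquad r^{\dim E^u}\rho(X_2)\le Cv_r\,\rho(X_3).
\]
So $\rho(X_0)\le C\rho(X_3)$ for all small $r$, and $\Theta(x,O)\le C\,\Theta(x',O')$.
\end{proof}

For $C^2$ maps, the ergodicity in (b) below is the theorem of \cite{BW}, and (c) is a form of \cite[Theorem D]{ASV}.

\begin{cor}\label{conseq}
\begin{enumerate}
\item[(a)] If $\rho$ is balanced on $\Omega$ and $X\subset\Omega$ is compact, then $\pi_*(\rho|X)\ll\mu$.
\item[(b)] The measure $\mu$ is ergodic, and it is the only $f$-invariant balanced probability on $M$. If $f_k\to f$ boundedly and $\nu_k$ is an $su$-Gibbs state of $f_k$, then $\nu_k\to\mu$.
\item[(c)] Let $a$ be a measurable section of $\PV$ such that $a_*\mu$ is balanced. Then $a$ agrees almost everywhere with a continuous section whose graph is saturated.
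\end{enumerate}
\end{cor}

\begin{proof}
(a) By the Lebesgue differentiation theorem, all points of $\Omega$ over almost every $x$ are finite. By accessibility and Proposition \ref{harnack}, every point of $\Omega$ is finite. By compactness, $\pi_*(\rho|X)$ has finite upper density at every point of $M$. Such a measure is absolutely continuous.

(b) A balanced probability on $M$ is absolutely continuous, by the same argument. If its density vanished on a set of positive volume, there would be a null point. Then all points would be null, which is impossible. So every balanced probability is equivalent to $\mu$.

This applies to the ergodic components of $\mu$, so $\mu$ is ergodic, and uniqueness follows. Finally, the $\nu_k$ are balanced with uniform constants, and the operators $U^*_r$ of $f_k$ converge uniformly on each continuous function. Hence every limit of $\nu_k$ is invariant and balanced.

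(c) For almost every $x$, the differentiation theorem shows that $a(x)$ is the only point of $\PV_x$ that is not null. By accessibility every fiber contains exactly one such point. These points form a saturated graph $\Gamma$.

Fix a point of $\Gamma$, and let $\Gamma_n\subset\Gamma$ be the compact set reached from it by at most $n$ holonomies along arcs of length at most $1$. The sets $\pi\Gamma_n$ cover $M$, so by Baire's theorem one of them has interior. The union of their interiors is a union of stable leaves and of unstable leaves, so it is $M$. By compactness $\pi\Gamma_n=M$ for some $n$. Thus $\Gamma=\Gamma_n$ is compact, and it is the graph of a continuous section.
\end{proof}

\section{Limits of almost invariant measures}

From now on we are in the setting of Theorem B. Put
\[
A_k=|\det F_k|^{-1/2}F_k,\qquad A=|\det F|^{-1/2}F,
\]
and normalize the holonomies in the same way. All these maps preserve area on the fibers, and $A_k\to A$. Fix $L>0$ with $\|A_k^{\pm1}\|,\|A^{\pm1}\|\le e^L$.

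Let $\hat\nu_k$ be the measure on $V$ obtained by integrating the area of the fibers against $\nu_k$. It is $A_k$-invariant. Put $w(z)=1+|z|$ for $z\in V$.

\begin{defn}
A Borel function $h\colon V\to[0,1]$ with bounded support is \emph{$K$-almost invariant} for $A_k$ if
\[
\int w\,|h\circ A_k^{-1}-h|\,d\hat\nu_k\le K .
\]
The image of $h\hat\nu_k$ under $z\mapsto[z]$ is a finite measure on $\PV$, which we denote by $\rho_h$.
\end{defn}

For a continuous function $\varphi$ on $\PV$ and a given $*\in\{s,u\}$, put
\[
\varphi^{[n]}(p)=\max\{\varphi(H^*_{x,y}p):y\in W^*_{\theta^n}(x)\},\qquad p\in\PV_x .
\]
In the next statement, the holonomies and the operators are those of $A_k$. The point is that the error term does not grow with the mass of $\rho_h$.

\begin{prop}\label{almost}
Given $K$, there are constants $C_n$, $n\ge0$, with the following property. If $h$ is $K$-almost invariant for some $A_k$, then there is a measure $\varepsilon$ on $\PV$, of mass at most $1$, such that
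\begin{equation}\label{abal}
\int\varphi\,U^*_{r_0}\psi\,d\rho_h\le C_0\int\psi^{[n]}\,U^*_1\varphi^{[n]}\,d\rho_h+C_n\int(\varphi^{[n]}+\psi)\,d\varepsilon
\end{equation}
for $*=s,u$, all $n\ge1$ and all continuous $\varphi,\psi\colon\PV\to[0,1]$.
\end{prop}

\begin{proof}
We treat $*=u$. The stable case is the same argument for $A_k^{-1}$, for which $h$ is $e^LK$-almost invariant. Integrals written without a measure are taken against $\hat\nu_k$.

Fix $\sigma$ as in Lemma \ref{part}(c). Since holonomies preserve area, $\E_n$ is the conditional expectation for $\hat\nu_k$ with respect to the lift of $f_k^{-n}\xi^\sigma$ to $V$ by holonomies. We have $\E_0\E_n=\E_0$ and
\[
\E_nh=\big(\E_0(h\circ A_k^{-n})\big)\circ A_k^n .
\]
Let $e_n=(\sqrt{\E_nh}-\sqrt{\E_0h})^2$ and $\eta(x)=-x\log x$. From the inequality $(\sqrt x-\sqrt y)^2\le x\log(x/y)-x+y$ we get
\[
\int e_n\le\int\eta(\E_0h)-\int\eta(\E_nh)=\int\Big[\eta(\E_0h)-\eta\big(\E_0(h\circ A_k^{-n})\big)\Big].
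\]
These integrals are finite because the supports are bounded.

For $x,y\in[0,1]$ and $w\ge1$ we have
\[
|\eta(x)-\eta(y)|\le C|x-y|^{3/4}\le C\big(w|x-y|+w^{-3}\big).
\]
The function $w^{-3}$ is integrable on the plane, and $w$ varies by a bounded factor on each lifted atom. Hence
\begin{equation}\label{entropy}
\int e_n\le C+C\int w\,|h\circ A_k^{-n}-h|\le C+CKne^{Ln}=:B_n .
\end{equation}

Regard $\varphi$ and $\psi$ as functions on $V\setminus0$. The atom of $x$ in $f_k^{-n}\xi^\sigma$ lies in $W^u_{\theta^n}(x)$. Thus $\varphi\le\E_n\varphi^{[n]}$ and $\E_n\psi\le\psi^{[n]}$. Each of $\E_0h$ and $\E_nh$ is at most twice the other plus $2e_n$. The functions $\widetilde U\psi$ and $\widetilde U\varphi^{[n]}$ are bounded, and constant on the lifted atoms of $\xi^\sigma$. With \eqref{swap}, this gives
\begin{align*}
\int\varphi\,(\widetilde U\psi)\,h&\le\int\varphi^{[n]}(\widetilde U\psi)\,\E_nh\le2\int\varphi^{[n]}(\widetilde U\psi)\,\E_0h+C\int\varphi^{[n]}e_n,\\
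\int\varphi^{[n]}(\widetilde U\psi)\,\E_0h&\le D\int\psi\,(\widetilde U\varphi^{[n]})\,\E_0h\le2D\int\psi\,(\widetilde U\varphi^{[n]})\,\E_nh+C\int\psi\,e_n\\
&\le2D\int\psi^{[n]}(U^u_1\varphi^{[n]})\,h+C\int\psi\,e_n .
\end{align*}
Now average over $\sigma$. Let $\varepsilon^u_n$ be the image in $\PV$ of the mean of the measures $e_n\hat\nu_k$. By \eqref{entropy} its mass is at most $B_n$. Define $\varepsilon^s_n$ in the same way, enlarging $B_n$ if necessary. Then \eqref{abal} holds with $C_0=8D$, $C_n=C2^nB_n$ and
\[
\varepsilon=\sum_{n\ge1}2^{-n-1}B_n^{-1}(\varepsilon^s_n+\varepsilon^u_n).\qedhere
\]
\end{proof}

Inequality \eqref{abal} is preserved when both measures are multiplied by a constant. It is also preserved when the cocycle, its holonomies and both measures are transported by a continuous automorphism of $V$ over the identity.

\begin{lemma}\label{limit}
Let $A'_j\to A$ be cocycles with holonomies over a subsequence of $(f_k)$. Let $\rho'_j,\varepsilon'_j$ be finite measures satisfying \eqref{abal} for $A'_j$, with constants independent of $j$. Let $\Omega\subset\PV$ be open, saturated and $A$-invariant. Suppose that $\varepsilon'_j$ and $|(A'_j)_*\rho'_j-\rho'_j|$ tend to zero on compact subsets of $\Omega$.
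\begin{enumerate}
\item[(a)] The set $Y$ of points of $\Omega$ having a neighborhood $O$ with $\sup_j\rho'_j(O)<\infty$ is saturated and $A$-invariant.
\item[(b)] If $Y=\Omega$, then a subsequence of $\rho'_j$ converges vaguely to an $A$-invariant balanced measure on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements about $A$-invariance follow directly from the hypothesis.

Let $\varphi,\psi\in C_c(\Omega)$ take values in $[0,1]$. Let $\varphi',\psi'\in C_c(\Omega)$ be non-negative, with $\varphi'>\varphi$ on $\operatorname{supp}\varphi$ and $\psi'>\psi$ on $\operatorname{supp}\psi$. Since the holonomies converge, there is $n$ such that $\varphi^{[n]}\le\varphi'$ and $\psi^{[n]}\le\psi'$ for all large $j$. Thus
\begin{equation}\label{asym}
\int\varphi\,U^{*,j}_{r_0}\psi\,d\rho'_j\le C_0\int\psi'\,U^{*,j}_1\varphi'\,d\rho'_j+o(1).
\end{equation}
Moreover $U^{*,j}_r\psi\to U^*_r\psi$ uniformly, and the same holds for $\varphi'$.

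Suppose that $q=H^*_{x,y}p$ lies in $Y$, with $d^*(x,y)<r_0$. Choose $\varphi(p)>0$ and $\psi(q)>0$, with $\psi'$ supported in a small neighborhood of $q$. The right side of \eqref{asym} is then bounded. For large $j$, the integrand on the left has a positive lower bound on a fixed neighborhood of $p$. So $p\in Y$, and (a) follows.

For (b), extract a vague limit, pass to the limit in \eqref{asym}, and let $\varphi'\downarrow\varphi$ and $\psi'\downarrow\psi$.
\end{proof}

\section{Characterization of discontinuity points}

Let $\lambda_k=\lambda_+(A_k,\nu_k)\ge0$ and $\lambda=\lambda_+(A,\mu)$. Throughout this section we assume that
\begin{equation}\label{drop}
\lim_k\lambda_k<\lambda .
\end{equation}
In particular $\lambda>0$. Let $a$ and $b$ be the Oseledets directions of $A$ with exponents $\lambda$ and $-\lambda$, and put $m^a=a_*\mu$ and $m^b=b_*\mu$.

For $p=[z]$ and $j\in\mathbb Z$, write $S_j(p)=\log(|A^jz|/|z|)$ and $\Lambda=S_1$. Define $S^k_j$ and $\Lambda_k$ in the same way for $A_k$. We recall two standard facts \cite[Chapters 5 and 6]{V}. Every $A$-invariant probability on $\PV$ over $\mu$ has the form $(1-\delta)m^a+\delta m^b$, and it gives $\Lambda$ the mean $(1-2\delta)\lambda$. Also, there is an ergodic $A_k$-invariant probability $m_k$ on $\PV$ over $\nu_k$ with $\int\Lambda_k\,dm_k=\lambda_k$.

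By Corollary \ref{conseq}(b) and \eqref{drop}, after passing to a subsequence we have
\[
m_k\to(1-\delta)m^a+\delta m^b\qquad\text{with }\delta>0 .
\]

\subsection{Construction of almost invariant functions}
For an integer $T_k$, to be chosen below, define
\[
\Phi_k(p)=\max_{i,j\ge0,\ i+j\le T_k}\ \min\{-S^k_{-i}(p),\,-S^k_j(p)\}.
\]
This is a continuous function with $0\le\Phi_k\le LT_k$. It is large when a vector in the direction $p$ is much shorter both at some past time and at some future time.

If $\Phi_k(p)>0$, the optimal pair has $j\ge1$. Replacing it by $(i+1,j-1)$ shows that $\Phi_k(A_kp)\ge\Phi_k(p)+\Lambda_k(p)$. If $\Phi_k(A_kp)>0$, the opposite inequality follows in the same way. Hence for every $p$,
\begin{equation}\label{Phi}
\Phi_k(A_kp)=\Phi_k(p)+\Lambda_k(p)\qquad\text{or}\qquad\Phi_k(p),\Phi_k(A_kp)\le L .
\end{equation}

\begin{lemma}\label{deep}
The $T_k$ can be chosen so that, for every $\ell>0$ and every open set $O\subset\PV$ with $m^b(O)=1$,
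\[
\liminf_k m_k(O\cap\{\Phi_k>\ell\})\ge\delta .
\]
\end{lemma}

\begin{proof}
Let $\Psi^\pm_k=\sup_{j\ge0}(-S^k_{\pm j})$. We have $\liminf_{i\to\infty}S^k_{-i}\le0$ at $m_k$-almost every point. If $\lambda_k>0$, this follows from Birkhoff's theorem. If $\lambda_k=0$, it follows from Atkinson's theorem \cite{At}: the Birkhoff sums of a function of mean zero over an ergodic system accumulate at $0$ almost everywhere.

Applying this at $A_k^jp$ gives $\liminf_iS^k_{-i}(p)\le S^k_j(p)$ for every $j$. So $\Psi^-_k\ge\Psi^+_k$ almost everywhere. As $T_k\to\infty$, the function $\Phi_k$ therefore increases almost everywhere to $\Psi^+_k$. Choose $T_k$ so that $\Phi_k\ge\min\{\Psi^+_k,k\}-1$ outside a set of $m_k$-measure at most $1/k$.

The open sets $O_n=\{p\in O:\min_{0\le j\le n}S_j(p)<-\ell-2\}$ satisfy $m^b(O_n)\to1$. For fixed $n$ and large $k$ we have $\Psi^+_k>\ell+1$ on $O_n$. Since $\liminf_km_k(O_n)\ge\delta m^b(O_n)$, the lemma follows.
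\end{proof}

Given $p\in\PV_x$, let $(z_1,z_2)$ be orthonormal coordinates on $V_x$ whose first axis is $p$. Define
\[
R_k(p)=\{|z_1z_2|\le1,\ \ e^{-\Phi_k(p)}\le|z_2|\le1\}\subset V_x .
\]
This set has area $4\Phi_k(p)$, and for fixed $k$ it is bounded uniformly in $p$. With $m_{k,x}$ the disintegration of $m_k$ on the fibers, put
\[
h_k(z)=\int1_{R_k(p)}(z)\,dm_{k,x}(p)\quad(z\in V_x),\qquad\rho_k=\rho_{h_k}.
\]

\begin{lemma}\label{Kalmost}
There is $K$ such that every $h_k$ is $K$-almost invariant for $A_k$.
\end{lemma}

\begin{proof}
Since $m_k$ is invariant, it suffices to bound the integral of $w$ over the symmetric difference of $A_kR_k(p)$ and $R_k(A_kp)$, uniformly in $k$ and $p$. In the second case of \eqref{Phi}, both sets lie in a disk of fixed radius. So we assume the first case.

In the coordinates attached to $p$ and $A_kp$, with suitable signs, $A_k$ is upper triangular with diagonal entries $e^{\pm\Lambda_k(p)}$. A direct computation gives
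\[
A_kR_k(p)=\{|z_1z_2-cz_2^2|\le1,\ \ e^{-\Phi_k(A_kp)}\le|z_2|\le e^{-\Lambda_k(p)}\},\qquad|c|\le e^{2L}.
\]
The parts of the two sets where $|z_2|\ge e^{-L}$ lie in a disk of fixed radius. Where $|z_2|<e^{-L}$, the horizontal slices of the two sets differ by a translation by $cz_2$. Their symmetric difference has length at most $2|cz_2|$, and $w\le C/|z_2|$ on it. The integral is therefore bounded.
\end{proof}

\subsection{Continuity of the Oseledets directions}
The next conclusion corresponds to the description of discontinuity points in \cite{LMY2}. Here it comes from the measures $\rho_k$.

\begin{prop}\label{split}
Under assumption \eqref{drop}, the sections $a$ and $b$ agree almost everywhere with continuous sections that are everywhere distinct and invariant under $A$ and both holonomies.
\end{prop}

\begin{proof}
By Lemma \ref{deep}, the mass $\rho_k(\PV)=4\int\Phi_k\,dm_k$ tends to infinity. By Lemma \ref{Kalmost}, the total variation of $(A_k)_*\rho_k-\rho_k$ is at most $K$. Proposition \ref{almost} and Lemma \ref{limit}, with $\Omega=\PV$, show that a subsequence of $\rho_k/\rho_k(\PV)$ converges to an invariant balanced probability $\bar m$. Its projection to $M$ is invariant and balanced, so it equals $\mu$.

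The integrals
\[
\int\Lambda_k\,d\rho_k=\int\log|z|\;(h_k\circ A_k^{-1}-h_k)\,d\hat\nu_k
\]
are bounded, because $\log|z|$ is integrable near $0$ and lies between $0$ and $w$ for $|z|\ge1$. So $\int\Lambda\,d\bar m=0$, and $\bar m=\frac12(m^a+m^b)$.

The Borel set $X=\{\limsup_{n\to\infty}S_{-n}/n<0\}$ is invariant under unstable holonomies. It has full measure for $m^a$ and zero measure for $m^b$. Multiplying $\varphi$ and $\psi$ by $1_X$, or by $1-1_X$, we see that $m^a$ and $m^b$ both satisfy \eqref{bal} for $*=u$. The set $\{\limsup_{n\to\infty}S_n/n<0\}$ gives the same conclusion for $*=s$.

By Corollary \ref{conseq}(c), $a$ and $b$ agree almost everywhere with continuous holonomy-invariant sections. These are $A$-invariant by continuity. They differ at some point, and hence at every point by accessibility.
\end{proof}

\section{Proof of the theorems}

\subsection{Theorem B}
We have $\nu_k\to\mu$ by Corollary \ref{conseq}(b). Also
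\[
\lambda_\pm(F_k,\nu_k)=\pm\lambda_k+\frac12\int\log|\det F_k|\,d\nu_k ,
\]
so it suffices to prove that $\lambda_k\to\lambda$. The formula $\lambda_k=\inf_n\frac1n\int\log\|A_k^n\|\,d\nu_k$ gives $\limsup\lambda_k\le\lambda$. Suppose, for a contradiction, that \eqref{drop} holds along a subsequence.

By Proposition \ref{split}, we can change the metric of $V$ so that $a$ and $b$ are orthogonal. This changes no exponent. We carry out the constructions of Sections 5 and 6 again for the new metric. Let $\varepsilon_k$ be the measures that Proposition \ref{almost} associates to $h_k$. We may assume that they converge to a finite measure $\varepsilon_\infty$.

Write $z=z_a+z_b$ along the two directions, and define
\[
t\colon\PV\to[-\infty,\infty],\qquad t([z])=\log(|z_a|/|z_b|).
\]
The graph of $b$ is $\{t=-\infty\}$. The set $\Omega=\{|t|<\infty\}$ is open, saturated and $A$-invariant. On it we have $t\circ A-t=2\Lambda\circ a\circ\pi$, which is bounded by $2L$ in absolute value. By Birkhoff's theorem, for $\mu$-almost every $x$,
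\begin{equation}\label{escape}
t(A^np)\to\pm\infty\quad\text{as }n\to\pm\infty,\qquad\text{for all }p\in\Omega\cap\PV_x .
\end{equation}

\medskip\noindent\emph{Step 1: three estimates near $b$.}
First, for every integer $j\ge1$,
\begin{equation}\label{mass}
\liminf_k\rho_k\{|t+j|\le2\}\ge2\delta .
\end{equation}
To see this, consider in the coordinates attached to $p$ the set
\[
\{1/2\le|z_1z_2|\le1,\ \ e^{-j-1}\le|z_2/z_1|\le e^{-j+1}\}.
\]
It has area $2$, and it is contained in $R_k(p)$ when $\Phi_k(p)>j+1$. If $p$ belongs to a small neighborhood of the graph of $b$, depending on $j$, then all its vectors satisfy $|t+j|\le2$. So \eqref{mass} follows from Lemma \ref{deep}.

Second,
\begin{equation}\label{flux}
\lim_{j\to\infty}\ \sup_k\ |(A_k)_*\rho_k-\rho_k|\{t\le-j/2\}=0 .
\end{equation}
Indeed, the vectors with $t\le-j/2$ and $|z|\le W$ fill a set of area at most $2W^2e^{-j/2}$ in each fiber. The vectors with $|z|>W$ contribute at most $K/W$, by almost invariance. Take $W=e^{j/6}$.

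Third, the sets $\{-2j\le t\le-j/2\}$ are compact, and each point belongs to only finitely many of them. Since $\varepsilon_\infty$ is finite,
\begin{equation}\label{err}
\lim_{j\to\infty}\ \limsup_k\ \varepsilon_k\{-2j\le t\le-j/2\}=0 .
\end{equation}

\medskip\noindent\emph{Step 2: zooming in.}
Let $G_j$ be the automorphism of $V$ that multiplies $a$ by $e^{j/2}$ and $b$ by $e^{-j/2}$. It commutes with $A$ and its holonomies, and $t\circ G_j=t+j$. For fixed $j$, we therefore have $G_jA_kG_j^{-1}\to A$ as $k\to\infty$, together with the conjugated holonomies.

By \eqref{mass} and \eqref{err}, we can choose $k(j)\to\infty$ so fast that $A'_j=G_jA_{k(j)}G_j^{-1}\to A$ and
\[
c_j:=\rho_{k(j)}\{|t+j|\le L+2\}\ge\delta,\qquad\varepsilon_{k(j)}\{-2j\le t\le-j/2\}\to0 .
\]
Put $\rho'_j=c_j^{-1}(G_j)_*\rho_{k(j)}$ and $\varepsilon'_j=c_j^{-1}(G_j)_*\varepsilon_{k(j)}$. These measures satisfy \eqref{abal} for $A'_j$. Using \eqref{flux}, we obtain
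\begin{equation}\label{zoom}
\begin{gathered}
\rho'_j\{|t|\le L+2\}=1,\qquad\varepsilon'_j\{|t|\le j/2\}\to0,\\
|(A'_j)_*\rho'_j-\rho'_j|\{t\le j/2\}\to0 .
\end{gathered}
\end{equation}

So Lemma \ref{limit} applies, and the set $Y$ contains $\{|t|<L+2\}$. By accessibility, any point of $\Omega$ can be carried by holonomies to a fiber where \eqref{escape} holds. Some iterate of the resulting point then satisfies $|t|\le L$. Since $Y$ is saturated and invariant, we conclude that $Y=\Omega$.

A subsequence of $\rho'_j$ thus converges to an invariant balanced Radon measure $\rho$ on $\Omega$. It is non-zero, because $\rho\{|t|\le L+2\}\ge1$.

\medskip\noindent\emph{Step 3: computing the flux in two ways.}
Let $\psi\colon\PV\to[0,1]$ be a continuous function of $t$ that equals $1$ for $t\le-1$ and $0$ for $t\ge1$. By \eqref{zoom},
\[
\int(\psi\circ A'_j-\psi)\,d\rho'_j=\int\psi\;d\big((A'_j)_*\rho'_j-\rho'_j\big)\to0 .
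\]
The functions $\psi\circ A'_j-\psi$ converge uniformly to $\psi\circ A-\psi$. For large $j$ they are supported in the compact set $\{|t|\le2L+2\}$. Hence
\begin{equation}\label{zero}
\int(\psi\circ A-\psi)\,d\rho=0 .
\end{equation}

On the other hand, Corollary \ref{conseq}(a) shows that \eqref{escape} holds at $\rho$-almost every point. Almost every orbit therefore meets the set
\[
X=\{p\in\Omega:\ t(p)\le0\ \text{ and }\ t(A^np)>0\text{ for all }n\ge1\}
\]
exactly once. Since $\rho$ is invariant and non-zero, $\rho(X)>0$. The function $\psi\circ A-\psi$ is $\rho$-integrable, so
\[
\int(\psi\circ A-\psi)\,d\rho=\int_X\ \sum_{n\in\mathbb Z}\big(\psi\circ A^{n+1}-\psi\circ A^n\big)\,d\rho=-\rho(X)<0 .
\]
This contradicts \eqref{zero}, and Theorem B is proved. \qed

\subsection{Theorem A and its corollary}
Suppose that Theorem A fails. Then there are volume-preserving maps $f_k\to f$ boundedly such that, on a set of positive volume, some center exponent of $f_k$ is at distance at least $\epsilon$ from the corresponding exponent of $f$. Choose an ergodic component $\nu_k$ of the invariant volume of $f_k$ that has the same property and is an $su$-Gibbs state.

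The dominated splitting of $E^c$ persists for $f_k$. On a one-dimensional summand, the exponent is the integral of a function that converges uniformly, so it converges because $\nu_k\to\mu$. On a two-dimensional summand, the exponents converge by Proposition \ref{hol} and Theorem B. Thus all center exponents converge, which is a contradiction.

Openness of non-uniform hyperbolicity follows at once. By Pesin's formula \cite{P}, the entropy of the volume is the integral of $\log J^u$ plus the sum of the positive center exponents. The first term is continuous by Corollary \ref{conseq}(b), and the second by Theorem A. \qed

\subsection{Theorem C}
Every $su$-Gibbs state of $f$ is balanced, by \eqref{swap}. It is therefore equal to $\mu$, by Corollary \ref{conseq}(b). \qed

\end{document}
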